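\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\renewcommand{\P}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\slope}{\operatorname{sl}}

\title[Second main theorem for moving hyperplanes]{The Cartan--Nochka second main theorem for moving hyperplanes with truncated counting functions and unicity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the second main theorem for meromorphic mappings of $\C^m$ into $\P^n(\C)$ and moving hyperplanes with the same coefficient and the same truncation level as for fixed hyperplanes. This extends Yamanoi's theorem on small functions to all dimensions. As an application, we prove a unicity theorem in which the number of moving hyperplanes is linear in $n$.
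\end{abstract}

\maketitle

\section{Introduction}

For $q$ fixed hyperplanes in general position and a mapping which spans a $k$-dimensional subspace of $\P^n(\C)$, the theorem of Cartan and Nochka \cite{Noc,Nog} has the coefficient $q-2n+k-1$ and the truncation level $k$. For moving hyperplanes and $n\ge2$, these two features have been obtained only separately.

Let $f:\C^m\to\P^n(\C)$ and $a_1,\dots,a_q:\C^m\to\P^n(\C)^*$ be meromorphic mappings. We assume throughout that the $a_i$ are in general position and that $(f,a_i)\not\equiv0$. Let $\cR$ be the field generated over $\C$ by the ratios of the coordinates of each $a_i$, and let $k+1=\operatorname{rank}_{\cR}(f)$ be the rank of the coordinates of $f$ over $\cR$.

Ru and Stoll \cite{RS} obtained the coefficient $q-2n+k-1-\epsilon$ for slowly moving hyperplanes, without truncation. Their method allows a truncation, but at a level depending on $\epsilon$ and $q$; see for instance \cite{DT}. With truncation at level $n$, Ru and Wang \cite{RW} obtained the coefficient $q/(n(2n+1))$, and Thai and Quang \cite{TQ} obtained $q/(2n+1)$. The strongest results of this kind known to us are due to Quang.

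\medskip\noindent
\textbf{Theorem A} (\cite[Theorem 1.1]{Q1}, \cite[Theorems 1.1 and 1.2]{Q2}). {\it If $q\ge2n-k+2$, then
$$\|\quad c\,T_f(r)\le\sum_{i=1}^qN^{[k]}_{(f,a_i)}(r)+o(T_f(r))+O(\max_iT_{a_i}(r))$$
holds with $c=\frac q{2n-k+2}$, with $c=\frac{q-n+2k-1}{n+k+1}$, and with $c=\frac{q-n+k}{n+2}$. If $q\ge(n-k+1)(k+2)$, it holds with $c=\frac q{k+2}$.}

\medskip
In dimension one the sharp result is known.

\medskip\noindent
\textbf{Theorem B} (Yamanoi \cite{Y}). {\it Let $f$ be a nonconstant meromorphic function on $\C$, and let $a_1,\dots,a_q$ be distinct small functions with respect to $f$. Then for every $\epsilon>0$, outside an exceptional set of radii,
$$(q-2-\epsilon)T_f(r)\le\sum_{i=1}^qN^{[1]}_{(f,a_i)}(r).$$}

Our main purpose is to prove the corresponding theorem in all dimensions.

\begin{theorem}\label{main}
Let $f:\C^m\to\P^n(\C)$ be a meromorphic mapping. Let $\{a_i\}_{i=1}^q$ be meromorphic mappings of $\C^m$ into $\P^n(\C)^*$ in general position with $(f,a_i)\not\equiv0$. Put $k+1=\operatorname{rank}_{\cR}(f)$ and assume $q\ge2n-k+2$. Then for every $\epsilon>0$,
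$$\|\quad(q-2n+k-1-\epsilon)\,T_f(r)\le\sum_{i=1}^qN^{[k]}_{(f,a_i)}(r)+O(\max_{1\le i\le q}T_{a_i}(r)).$$
\end{theorem}

The implied constant and the exceptional set depend on $\epsilon$. If the $a_i$ are slowly moving, that is, $T_{a_i}(r)=o(T_f(r))$, we may let $\epsilon$ tend to $0$ slowly with $r$. This gives the following.

\begin{corollary}\label{cor}
If moreover the $a_i$ are slowly moving, then
$$\|\quad(q-2n+k-1)\,T_f(r)\le\sum_{i=1}^qN^{[k]}_{(f,a_i)}(r)+o(T_f(r)).$$
In particular, if $f$ is linearly nondegenerate over $\cR$, the coefficient is $q-n-1$ and the truncation level is $n$.
\end{corollary}

\noindent\textit{Remark.} 1) The number $q-2n+k-1$ is at least as large as each coefficient in Theorem A. It grows by $1$ with each further hyperplane, whereas those coefficients grow by at most $1/(k+2)$.

2) The constants are those of the case of fixed hyperplanes. For $k=n$, the curve $f=(1:e^z:\dots:e^{nz})$ shows that neither can be improved. It omits the $n+1$ coordinate hyperplanes. Also, the hyperplanes with $(f,a_i)=(e^z-i)^n$ exclude the truncation level $n-1$ when $q$ is large.

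\medskip
As an application, we prove the following unicity theorem.

\begin{theorem}\label{uni}
Let $f,g:\C^m\to\P^n(\C)$ be nonconstant meromorphic mappings, and let $\{a_i\}_{i=1}^q$ be slowly moving hyperplanes (with respect to $f$) in general position. Assume that $(f,a_i)$ and $(g,a_i)$ are nonzero and have the same zero set $Z_i$, that $\dim(Z_i\cap Z_j)\le m-2$ for $i\ne j$, and that $f=g$ on $\bigcup Z_i$. Then $f=g$ in each of the following cases:

\textup{(a)} $q>n+1+\sqrt{5n^2-2n+1}$;

\textup{(b)} $q\ge2n+3$, and $f$ and $g$ are linearly nondegenerate over $\cR$.
\end{theorem}

In \cite[Theorem 1.3(b)]{Q1} the condition is $q>3n^2+n+2$. The number $2n+3$ is the one found by Chen and Yan \cite{CY} for fixed hyperplanes.

The proof of Theorem \ref{main} replaces the logarithm of the Wronskian by a potential $w$ built from the entropy of a finite set of linear forms in $f$. The potential makes sense for moving targets, and it is subharmonic on a large scale. A local comparison with Wronskians then yields the truncation level.

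Several ideas are borrowed. The almost invariant sets of coefficients go back to Steinmetz \cite{St}. Working on small discs where the targets are almost constant is Yamanoi's strategy \cite{Y}, and comparing subharmonic functions on discs is in the spirit of Eremenko and Sodin \cite{ES}. Lemma \ref{const} combines the associated curves of Ahlfors with a minimization suggested by Kiselman's principle \cite{Ki}. Lemma \ref{cluster} is an inequality of Brownawell--Masser type \cite{BM}, and its proof uses a Harder--Narasimhan filtration as in \cite{FW}.

\section{Basic notions and auxiliary results}

\noindent{\bf (a) Nevanlinna theory.}
We use the notation of \cite{Q1}. Mappings are given by reduced representations, $(f,a_i)=\sum_jf_ja_{ij}$, and norms of vectors are Euclidean. Up to a constant, $T_f(r)$ is the mean of $\log\|f\|$ on the sphere of radius $r$. The function $N^{[k]}_\varphi(r)$ counts the zeros of $\varphi$ with multiplicities truncated at $k$. General position means that $\det a_J\not\equiv0$ for every set $J$ of $n+1$ indices. The sign $\|$ means that a statement holds outside a set of radii of finite Lebesgue measure.

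In the plane, $D_t=\{|z|<t\}$, and $tD$ is the disc $D$ dilated by $t$ about its centre. The Laplacian is normalized by $\Delta\log|z|=\delta_0$.

\medskip\noindent{\bf (b) Nochka weights.}

\begin{lemma}[\cite{Noc,Nog}]\label{nochka}
Let $q>2n-k+1$ nonzero vectors in $\C^{k+1}$ be given, any $n+1$ of which span. There are numbers $0<\omega_i\le\tilde\omega\le1$ such that $\sum\omega_i=\tilde\omega(q-2n+k-1)+k+1$, and $\sum_{i\in I}\omega_i\le\rk I$ whenever $\sharp I\le n+1$.
\end{lemma}

Let $y_1,\dots,y_q\ge0$, and let $y^*$ be the $(n+1)$-th largest of them. Choose a basis $I$ greedily, in decreasing order of the $y_i$. Applying the lemma to the sets $\{i:y_i>t\}$ for $t\ge y^*$ and integrating in $t$, we get
\begin{equation}\label{greedy}
\sum_{i=1}^q\omega_iy_i\le\sum_{i\in I}y_i+qy^*.
\end{equation}

\noindent{\bf (c) The entropy potential.}
Let $\Omega$ be a finite set with weights $p_\alpha>0$. For a subset $A$ and a partition $\cP$ put
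$$p(A)=\sum_{\alpha\in A}p_\alpha,\qquad\kappa(A)=\sum_{\alpha\in A}p_\alpha\log\frac{p(A)}{p_\alpha},\qquad\kappa(\cP)=\sum_{A\in\cP}\kappa(A),$$
and let $H=\kappa(\Omega)$. Up to the factor $p(\Omega)$, the number $\kappa(\cP)$ is the conditional entropy of a random point given its block. Hence (see \cite{CT}) it increases when $\cP$ becomes coarser, and
\begin{equation}\label{super}
\kappa(\cP)+\kappa(\cP')\le\kappa(\cP\wedge\cP')+\kappa(\mathcal Q)\quad\text{if $\cP$ and $\cP'$ refine $\mathcal Q$.}
\end{equation}
Here $\wedge$ denotes the common refinement.

Define real numbers $c_A$, for $\sharp A\ge2$, by the identities $\kappa(B)=\sum_{A\subset B}c_A$. An \emph{edge} is a two-element subset of $\Omega$, and $E(A)$ is the set of edges in $A$. We write $A\prec\cC$ if $A$ lies in a block of the partition $\cC$. For a positive function $d$ on the edges, put
$$w_\cC(d)=\sum_{A\prec\cC}\frac{c_A}2\log\sum_{e\in E(A)}d_e^2,\qquad w=w_{\{\Omega\}}.$$
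Then $w_\cC(td)=w_\cC(d)+\kappa(\cC)\log t$, and $w_\cC$ is a Lipschitz function of $\log d$.

We call $d$ a quasi-metric if $d_{\alpha\gamma}\le Q\max(d_{\alpha\beta},d_{\beta\gamma})$ for a constant $Q$. Let $\cP_t$ be the partition into the components of the graph with edges $\{\log d_e\le t\}$. Then $d$ is comparable to the ultrametric defined by these partitions. Therefore
\begin{equation}\label{int}
w_\cC(d)=\int_\R\bigl(\kappa(\cC)1_{t>0}-\kappa(\cP_t\wedge\cC)\bigr)\,dt+O(1).
\end{equation}
Here and in the next lemma the constants depend only on $\Omega$, $p$ and $Q$.

A \emph{hierarchy} is a family of nonempty subsets, containing $\Omega$ and the singletons, any two of which are nested or disjoint. Its members other than singletons are \emph{nodes}. The \emph{children} of a node $N$ are its maximal proper submembers. The \emph{edges of $N$} are those joining two different children.

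Choose a representative in each child of $N$, and give it the weight of that child. Let $w_N$ and $H_N$ be the quantities $w$ and $H$ for this weighted set. For an edge $e$ of $N$, let $\bar e$ be the edge joining the corresponding representatives. The chain rule for entropy gives $\sum_NH_N=H$.

\begin{lemma}\label{rules}
Let $d$ and $d'$ be quasi-metrics.

\textup{(i)} If $d_e\le d'_e$ for all $e\prec\cC$, then $w_\cC(d)\le w_\cC(d')+C$. If $d\le d'$ on all edges, then $(w-w_\cC)(d)\le(w-w_\cC)(d')+C$.

\textup{(ii)} If every edge of each node is at least as long as every edge inside its children, then $w(d)=\sum_Nw_N(d)+O(1)$.
\end{lemma}

\begin{proof}
(i) Apply \eqref{int}, on each block for the first assertion. For the second, note that $\kappa(\cP)-\kappa(\cP\wedge\cC)$ increases when $\cP$ becomes coarser, by \eqref{super}.

(ii) Let $N$ be the smallest node containing $A$, and let $\bar A$ be the set of representatives of the children of $N$ which meet $A$. The diameters of $A$ and $\bar A$ are comparable. By the chain rule for entropy and M\"obius inversion, the sum of the $c_A$ with given $N$ and $\bar A$ is the coefficient of $\bar A$ in $w_N$.
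\end{proof}

Now let $V$ be a complex vector space of dimension at most $k+1$, and let $x:\Omega\to V$ be injective. For a norm $\nu$ on $V$, write $w(\nu)$ for the potential of the metric $\nu(x_\alpha-x_\beta)$. The Hermitian norms form a symmetric space, whose geodesics are $\nu_t(v)=\nu(e^{tA}v)$ with $A$ self-adjoint for $\nu$.

\begin{lemma}\label{convex}
There is a Lipschitz, geodesically convex function $\phi$ on the space of Hermitian norms such that $|\phi(\nu)-w(\nu)|\le C$, where $C$ depends only on $\Omega$, $p$ and $k$.
\end{lemma}

\begin{proof}
We may assume $p(\Omega)=1$. Let $X$ be a random point with law $p$, and let $Z_\nu$ be an independent standard complex Gaussian vector for $\nu$. Let $I(\nu)$ be the mutual information of $X$ and $Y=x_X+Z_\nu$. Put
$$\phi(\nu)=\int_\R\bigl(I(e^{-t}\nu)-H1_{t<0}\bigr)\,dt.$$

Fix $t$. Among the numbers $e^{-t}\nu(x_\alpha-x_\beta)$, let $\delta_-$ be the largest one that is at most $1$, and let $\delta_+$ be the smallest one exceeding $1$ (or $\infty$). For the norm $e^{-t}\nu$, the blocks of $\cP_t$ have diameter at most $C\delta_-$ and mutual distances at least $\delta_+$. The information about $X$ given its block is at most $C\delta_-^2$, by the capacity bound for the Gaussian channel. The entropy of the block given $Y$ is at most $C/\delta_+$, by the inequalities of Chebyshev and Fano. Thus
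$$|I(e^{-t}\nu)-(H-\kappa(\cP_t))|\le C(\delta_-^2+\delta_+^{-1}).$$
The right side has bounded integral in $t$, so $|\phi-w|\le C$ by \eqref{int}. Also, $\phi$ is increasing in $\nu$ and $\phi(e^s\nu)=\phi(\nu)+Hs$, so $\phi$ is Lipschitz.

Every geodesic is a line in a family $\nu_{\mathbf t}(v)^2=\sum e^{2t_j}|v_j|^2$. Observing $Y$ for this norm is equivalent to observing the paths $s\,x_{X,j}+B_j(s)$, $0\le s\le e^{2t_j}$, where the $B_j$ are independent complex Brownian motions. Increments over disjoint intervals are independent given $X$. For observations which are independent given $X$, we have $I(X;Y_1\mid Y_0,Y_2)\le I(X;Y_1\mid Y_0)$.

It follows that $I$, and hence $\phi$, is submodular in $\mathbf t$. After mollification, the Hessian of $\phi$ has nonpositive entries off the diagonal. Its row sums vanish, since $\phi(e^s\nu)=\phi(\nu)+Hs$. Such a matrix is positive semidefinite.
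\end{proof}

\noindent{\bf (d) Spaces of holomorphic functions.}
Suppose now that $V$ consists of holomorphic functions on a plane domain $U$, and that $\sharp\Omega\ge2$. Let $W$ denote the Wronskian. For $0\le l<\dim V$ put
$$W_l(z,\nu)=\sup\{|W(v_0,\dots,v_l)(z)|:\nu(v_i)\le1\}.$$

\begin{lemma}\label{const}
Let $\lambda>0$ be smooth on $U$, with $\log\lambda$ subharmonic. There is a function $\Psi$ on $U$ such that
\begin{equation}\label{psi}
\Delta\Psi\ge-C(\lambda^2+\Delta\log\lambda)
\end{equation}
and, for $z$ outside a discrete set and every norm $\nu$ on $V$,
$$w\bigl(|x_\alpha(z)-x_\beta(z)|\bigr)-C\le\Psi(z)\le w(\nu)+H\max_l\frac1{l+1}\log\frac{W_l(z,\nu)}{\lambda(z)^{l(l+1)/2}}+C.$$
The constant $C$ depends only on $\Omega$, $p$ and $k$.
\end{lemma}

\begin{proof}
Let $F_l(z)\in\bigwedge^{l+1}V^*$ be the exterior product of the functionals $v\mapsto v^{(j)}(z)$, $0\le j\le l$. For Hermitian $\nu$, the norm $|F_l|_\nu$ is comparable to $W_l$. With $\beta=4\dim V$, put
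$$m_l=\bigl(|F_l|_\nu\lambda^{-l(l+1)/2}\bigr)^{1/(l+1)},\quad S=\frac1\beta\log\sum_lm_l^\beta,\quad\Psi(z)=\inf_\nu\bigl(\phi(\nu)+HS(z,\nu)\bigr).$$
The upper bound follows because every norm is comparable to a Hermitian one. The lower bound follows from Lemma \ref{rules}(i), since $|v(z)|\le m_0\nu(v)$ and $S\ge\log m_0$.

The function $\Psi$ is locally bounded above, so it suffices to prove \eqref{psi} away from the zeros of the Wronskian of $V$. Add to $\phi$ the term $\varepsilon\operatorname{tr}(P+P^{-1})$, where $P$ is the Gram matrix of $\nu$ in a fixed basis. This term has positive definite Hessian and superlinear growth, and the new infima decrease to $\Psi$ as $\varepsilon\to0$. For fixed $\varepsilon$, we may replace $\phi$ by its smooth averages over $GL(V)$, which are convex, are uniformly Lipschitz, and converge locally uniformly. So we may assume that $\phi$ is smooth, with positive definite Hessian and superlinear growth. Since $S$ is convex and Lipschitz in $\nu$, the minimizer $\nu(z)$ is then unique and smooth in $z$.

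We compute at a point, say $z=0$, with norms taken for $\nu(0)$. Write $\nu(z)(v)=|e^{A(z)}v|$, with $A(z)$ self-adjoint and $A(0)=0$. As $\nu(0)$ is a critical point, we may replace $A$ by its real-linear part when computing $\Delta\Psi(0)$. Then $\phi$ contributes a nonnegative amount, by convexity.

Let $\hat A$ be the operator induced on $\bigwedge^{l+1}V^*$, so that $|F_l|_{\nu(z)}=|e^{-\hat A}F_l|$. Up to a holomorphic factor, $F_l=\xi+z\xi'+O(z^2)$ with $|\xi|=1$ and $\xi'\perp\xi$. Let $y$ be the component of $\hat A\xi$ orthogonal to $\xi$. Modulo harmonic terms and $O(|z|^3)$,
$$\log|e^{-\hat A}F_l|=\tfrac12|z\xi'|^2-2\operatorname{Re}\langle y,z\xi'\rangle+|y|^2\ge-\tfrac12|z\xi'|^2.$$
We have $\xi'=0$ for $l=\dim V-1$. For smaller $l$, Pl\"ucker's formula gives
$$|\xi'|=\frac{|F_{l-1}||F_{l+1}|}{|F_l|^2}\le\lambda\Bigl(\frac{\max_jm_j}{m_l}\Bigr)^{2l+2},\qquad|F_{-1}|=1.$$
Finally, $\Delta S\ge\sum\pi_l\Delta\log m_l$, where $\pi_l=m_l^\beta/\sum_jm_j^\beta$. By the choice of $\beta$ we have $\pi_l|\xi'|^2\le\lambda^2$, and \eqref{psi} follows.
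\end{proof}

\section{A local second main theorem}

\noindent{\bf 3.1. Systems.}
Fix a weighted set $\Omega$, a number $0<\vartheta<1$, and a matroid of rank $k+1\ge2$ without loops on $\{1,\dots,q\}$. For each nonempty $I\subset\{1,\dots,q\}$ fix a partition $\cC_I$ of $\Omega$. We assume that $\cC_J$ refines $\cC_I$ for $J\subset I$, and that
\begin{equation}\label{data}
H=k+1,\qquad(1-\vartheta)\rk I\le\kappa(\cC_I)\le\rk I.
\end{equation}
In this section $c$ and $C$ are positive constants depending only on these data, and $C_K$ may also depend on a parameter $K$.

A \emph{system} on a plane domain consists of meromorphic maps $\mathbf f$ and $v_\alpha$ ($\alpha\in\Omega$) with values in $\C^{k+1}$, subject to two conditions. For an edge $e=\{\alpha,\beta\}$ we write $v_e=v_\alpha-v_\beta$, and similarly for other families.
\begin{itemize}
\item The functions $G_\alpha=\sum_jv_{\alpha j}\mathbf f_j$ are holomorphic and pairwise distinct.
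\item The $v_e$ with $e\prec\cC_I$ have rank at most $\rk I$ over the field of meromorphic functions.
\end{itemize}
The \emph{coefficients} of the system are the finitely many functions $b$ which occur when some $v_e$ is written as a combination of linearly independent $v_{e'}$. Let $\tau$ be the sum of their spherical area measures. For each nonempty set $F$ of edges put
$$u_F=\tfrac12\log\sum_{e\in F}|G_e|^2,\qquad\text{and let}\qquad\mu=\sum_F\Delta u_F.$$
Thus $\mu$ dominates the zero divisor of each $G_e$ and a constant times the spherical area of each $G_e/G_{e'}$. We write $w(z)$ and $w_I(z)$ for the values of $w$ and $w_{\cC_I}$ at the metric $|G_e(z)|$. Note that $|\Delta w|\le C\mu$.

A \emph{marking} is a finite set of pairs $(z,i)$, with integers $m_{z,i}>k/(1-\vartheta)$, satisfying the following condition. The indices marked at a point $z$ are independent, and for each nonempty set $J$ of them,
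$$\ord_zG_e\ge\min_{i\in J}m_{z,i}\qquad\text{for all }e\prec\cC_J.$$
Put $\sigma=\sum\bigl((1-\vartheta)m_{z,i}-k\bigr)\delta_z$. Every marked point is a zero of some $G_e$, and $\sigma\le C\mu$. If $I$ is the set of indices marked at $z$, then \eqref{int} and \eqref{data} give
\begin{equation}\label{leaf}
\Delta w(\{z\})\ge\Delta w_I(\{z\})\ge(1-\vartheta)\sum_{i\in I}m_{z,i}.
\end{equation}

The goal of this section is the following.

\begin{proposition}\label{local}
For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. For every marked system on $D_2$ and every $\chi\ge0$ with compact support in $D_1$ and $\|\chi\|_{C^2}\le1$,
$$\int w\,\Delta\chi\ge\int\chi\,d\sigma-\epsilon\,\mu(D_2)-C_\epsilon\bigl(\tau(D_2)+1\bigr).$$
\end{proposition}

\noindent{\bf 3.2. Clusters of marked points.}

\begin{lemma}\label{thin}
There is $c_0\in(0,1/4)$ with the following property. Let $\mathcal A=\{t_1<|z-a|<t_2\}$, with $t_2\ge100t_1\ge0$, and suppose $\mu(\mathcal A)\le2c_0$. Then no $G_e$ vanishes in $\mathcal A$. Moreover, each nonempty set $F$ of edges contains a \emph{dominant} edge $e(F)$, meaning that $|G_e|\le2|G_{e(F)}|$ on $\mathcal A'=\{3t_1<|z-a|<t_2/3\}$ for all $e\in F$.
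\end{lemma}

\begin{proof}
Zeros have mass at least $1$. Let $\varphi=G_e/G_{e'}$. By the length--area inequality, there is a circle on each side of $\mathcal A'$ whose image has spherical length at most $C\sqrt{c_0}$. (If $t_1=0$, take the inner circle arbitrarily small.) These images lie in two small discs. Outside those discs, the number of preimages between the circles is constant, and it is zero because the area is small. So $\varphi(\mathcal A')$ has spherical diameter at most $C\sqrt{c_0}$. Now choose $e(F)$ with the largest modulus at one point of $\mathcal A'$.
\end{proof}

The same argument shows that, if $\tau(10D)$ is small, each coefficient has spherical oscillation at most $C\tau(10D)^{1/2}$ on $5D$.

For a system on the whole disc $|z-a|<t_2$, let $n_e$ be the number of zeros of $G_e$ in $|z-a|\le t_1$. We define the \emph{slope}
$$\slope(w_I)=\sum_{A\prec\cC_I}c_A\,n_{e(E(A))}.$$
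It does not depend on the choice of dominant edges, since the quotient of two such functions has modulus in $[1/2,2]$ on $\mathcal A'$.

\begin{lemma}\label{num}
Let $1\le r\le s$ be integers, and let $x=(s-r)/2$. If $i$ runs over at most $r$ distinct integers in $[0,l]$, then $\sum(i-x)^+\le\frac rs\binom{l+1}2$.
\end{lemma}

\begin{proof}
Suppose that $j\le r$ terms are positive, and put $y=s-r$ and $t=l-j$. The sum is at most $\frac j2(2l+1-y-j)$, and
\begin{align*}
rl(l+1)-sj(2l+1-y-j)&=rt(t+1)+jy(r-j+y-2t-1)\\
&\ge j(t-y)(t-y+1)\ge0.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{cluster}
For every $K$ there is $R\ge100$ with the following property. Consider a marked system on $|z-a|<t_2$ with total mass $\mu\le K$, whose coefficients have spherical oscillation at most $1/R$. Assume that the annulus $t_1<|z-a|<t_2$ has mass at most $c_0$, and that $t_2\ge Rt_1$. Let there be $s\ge1$ marks, let $I$ be the set of their indices, and put $r=\rk I$. Then
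$$\slope(w_I)\ge(1-\vartheta)\sum m_{z,i}-(r-1)s+\binom r2.$$
\end{lemma}

\begin{proof}
The statement is empty for $K<1$. Assume it for $K-c_0$, and suppose that it fails for $K$ along a sequence with $R\to\infty$. We pass to subsequences freely, so that all discrete data are constant.

\textit{Step 1: rescaling.} Put the origin at a marked point. Let $t_*$ be the least $t\ge0$ with $\mu(t<|z|<t_2/2)\le2c_0$. If $t_*=0$, then all marks are at the origin and $s=r$, so \eqref{leaf} gives the result. Otherwise rescale so that $t_*=1$. The domains exhaust $\C$, all zeros lie in $\overline D_1$, and the slope is unchanged. The region $|z|\ge1$ has mass at least $2c_0$.

Let $a_j$ be the distinct limits of the marked points. Let $s_j$, $I_j$, $r_j$ be the data of the marks tending to $a_j$. By weak convergence of the measures, there are a small fixed $\delta$ and radii $\delta'\to0$ such that the annuli $\delta'<|z-a_j|<\delta$ have mass at most $c_0$. Each disc $|z-a_j|<\delta$ misses either the origin or the region $|z|\ge1$, so its mass is at most $K-c_0$. Hence the lemma holds for the slopes $\slope_j(w_{I_j})$ on these annuli.

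Put $x_j=(r-r_j)/2$ and $\Theta=\sum r_j/r\ge1$. We shall prove that
\begin{equation}\label{vertex}
\slope(w_I)\ge\sum_j\bigl(\slope_j(w_{I_j})-x_jr_j\bigr)-(\Theta-1)\binom r2.
\end{equation}
This suffices. Indeed, the right side is at least
$$(1-\vartheta)\sum m_{z,i}+\binom r2-\sum_j\bigl((r_j-1)s_j+r_j(r-r_j)\bigr),$$
and the last sum is at most $(r-1)s$ because $r_j\le s_j$.

\textit{Step 2: limits.} Write $G_e=P_eU_e$, with $P_e$ a monic polynomial and $U_e$ without zeros. The $P_e$ converge. By Lemma \ref{thin} and the maximum principle, one of $U_e/U_{e'}$ and its inverse is bounded by $C_K(1+|z|)^K$ on discs exhausting $\C$. By Harnack's and Liouville's theorems, $U_e/U_{e'}$ converges locally uniformly to a constant in $\P^1$.

This orders the edges into classes of comparable size. By the triangle inequality, the edges below a given class define an equivalence relation. We thus obtain a hierarchy on each block of $\cC_I$.

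Fix a node $N$ and an edge $e_0$ of $N$. For $e\subset N$, the quotient $G_e/U_{e_0}$ converges to a polynomial $Q_e$, which is nonzero exactly when $e$ is an edge of $N$. Let $V$ be the span of the $Q_e$, and let $V_j$ be the span of those with $e\prec\cC_{I_j}$. Then
$$\dim V\le r,\qquad\dim V_j\le r_j.$$
To see this, choose among the relevant $v_e$ a basis of maximal determinant at a generic point. The coefficients of the other $v_e$ have modulus at most $1$ there, so they converge to constants.

For a subspace $F\subset V$, let $\cP(F)$ be the partition of $N$ defined by the relation $Q_e\in F$. Put $\varrho(F)=\kappa(\cP(F))-\kappa(\cP(0))$. By \eqref{super},
$$\varrho(F)+\varrho(F')\le\varrho(F\cap F')+\varrho(F+F').$$
Starting from $F_0=0$, choose $F_i\supsetneq F_{i-1}$ to maximize
$$\beta_i=\frac{\varrho(F_i)-\varrho(F_{i-1})}{\dim F_i-\dim F_{i-1}},$$
until $V$ is reached. The $\beta_i$ are nonincreasing and nonnegative. For any $F$,
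$$\varrho(F\cap F_i)-\varrho(F\cap F_{i-1})\le\beta_i\bigl(\dim(F\cap F_i)-\dim(F\cap F_{i-1})\bigr).$$
With $b_i=\beta_i-\beta_{i+1}\ge0$, where $\beta_i=0$ beyond the last step, we obtain
\begin{equation}\label{HN}
\varrho(F)\le\sum_ib_i\dim(F\cap F_i),\quad\text{with equality for }F=V.
\end{equation}

\textit{Step 3: comparison of slopes.} Consider the sets $A$ whose smallest node is $N$. On the outer annulus, a dominant edge of $E(A)$ has $Q_e$ nonzero of maximal degree. On the annulus around $a_j$, it has $Q_e$ of minimal order at $a_j$.

Let $V_{<t}$ consist of the elements of $V$ of degree less than $t$. By \eqref{HN}, these sets $A$ contribute to $\slope(w_I)$ the amount
$$S=\sum_{t\ge1}\bigl(\varrho(V)-\varrho(V_{<t})\bigr)\ge\sum_ib_i\Bigl(\deg W(F_i)+\binom{\dim F_i}2\Bigr).$$
Here $W(F_i)$ is the Wronskian of a basis of $F_i$.

Let $V^t$ consist of the elements of order at least $t$ at $a_j$. The contribution to $\slope_j(w_{I_j})$ is $S_j=\sum_{t\ge1}\gamma_{j,t}$, where
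$$\gamma_{j,t}=\kappa(\cP(V^t)\wedge\cC_{I_j})-\kappa(\cP(0)\wedge\cC_{I_j}).$$
We have $\gamma_{j,t}\le\gamma_{j,0}$, and $\gamma_{j,t}\le\varrho(V^t\cap V_j)$ by \eqref{super}. Hence \eqref{HN} gives
$$S_j-x_j\gamma_{j,0}\le\sum_ib_i\sum_o(o-x_j)^+,$$
where $o$ runs over the vanishing orders of $F_i\cap V_j$ at $a_j$. These are at most $r_j$ of the orders $o_0<o_1<\cdots$ of $F_i$. Since $\ord_{a_j}W(F_i)=\sum_l(o_l-l)$, Lemma \ref{num} yields
$$S_j-x_j\gamma_{j,0}\le\sum_ib_i\Bigl(\ord_{a_j}W(F_i)+\frac{r_j}r\binom{\dim F_i}2\Bigr).$$
Summing over $j$, we get
$$\sum_j(S_j-x_j\gamma_{j,0})\le S+(\Theta-1)\frac{r-1}2\varrho(V).$$
Now sum over all nodes in all blocks. The numbers $\gamma_{j,0}$ add up to $\kappa(\cC_{I_j})\le r_j$, and the numbers $\varrho(V)$ add up to $\kappa(\cC_I)\le r$. This proves \eqref{vertex}.
\end{proof}

\noindent{\bf 3.3. Freezing the coefficients.}
Fix $K\ge1$. A \emph{cell} is a disc $D$ such that the closure of $10D$ lies in the domain and $\mu(10D)\le K$. Let $h_F$ be the least harmonic majorant of $u_F$ on $10D$, and put $h_e=h_{\{e\}}$. Then $|G_e|e^{-h_e}$ is the modulus of a Blaschke product of degree at most $K$. For every $F$ there is $e\in F$ with
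\begin{equation}\label{harnack}
0\le h_F-h_e\le C\bigl(1+\Delta u_F(10D)\bigr)\quad\text{on }5D.
\end{equation}
Indeed, $\min_{e\in F}(h_F-h_e)\le h_F-u_F+C$. The Green potential $h_F-u_F$ is at most $C\Delta u_F(10D)$ somewhere in $D$, and Harnack's inequality applies.

It follows that $d^0_e=e^{h_e(z)}$ is a quasi-metric with constant $C_K$ for $z\in5D$. The harmonic function $\hat w_I=\sum_{A\prec\cC_I}c_Ah_{E(A)}$ equals $w_{\cC_I}(d^0)$ up to $C_K$, and it equals $w_I$ up to $C_K$ in the mean on $D$. We define $\hat w$ in the same way.

Let $L$ be large in terms of $K$, and put $\eta=e^{-L^2}$. Fix a threshold $s_0\in[L,2L]$ and a cubic grid of side $\eta$ in $\R^3\supset\P^1$. A cell is \emph{slow} if $\tau(10D)\le\eta^4$. The \emph{label} of a slow cell with centre $z_D$ records
\begin{itemize}
\item the ordered pairs $(e,e')$ with $h_e(z_D)-h_{e'}(z_D)>s_0$;
\item the cube containing $b(z_D)$, for each coefficient $b$.
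\end{itemize}

\begin{lemma}\label{cell}
Let $\lambda$ be as in Lemma \ref{const}, on a subdomain $U$. For each label there is a function $\Psi$ on $U$ with the following property. Let $D$ be a slow cell of radius $\rho$ with this label, such that $10D\subset U$ and, on $10D$, both $1/L\le\rho\lambda\le1$ and $\max\lambda\le10\min\lambda$. Then
$$\rho^{-2}\int_D|\Psi-w|\le C_K\log L.$$
Moreover, for every $\chi\ge0$ in $C^2_c(D)$ with $|\nabla\chi|\le C/\rho$,
$$\int\Psi\,\Delta\chi\ge\int\chi\,d\sigma-C\int\chi\,(\lambda^2+\Delta\log\lambda)-\frac{C_K\,\mu(D)}{\log L}.$$
\end{lemma}

\begin{proof}
\textit{Step 1: definition of $\Psi$.} Join two edges if the label records neither of their orderings. The components of this graph are ordered classes, separated by gaps greater than $L$ at the centre. By the quasi-triangle inequality, the edges below a given class define an equivalence relation. So the label determines a hierarchy.

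By \eqref{harnack} and Harnack's inequality, on $4D$ we have
\begin{equation}\label{gap}
|h_e-h_{e'}|\le C_KL,\qquad h_e-h_{e''}\ge cL,
\end{equation}
whenever $e,e'$ are edges of a node and $e''$ lies inside one of its children.

Fix a generic point $z_*$ in one cell with this label. For each node $N$, choose among the $v_e$, $e\subset N$, a basis of their span with maximal determinant at $z_*$. Write each $G_e$, $e\subset N$, in terms of the corresponding functions, and replace the coefficients by their values at $z_*$. These values have modulus at most $1$. Call the result $\tilde G_e$.

The $\tilde G_e$ are the differences of a family indexed by $N$, and they span a space $V$ of dimension at most $k+1$. Those with $e\prec\cC_I$ span a space $V'$ of dimension at most $\rk I$. For every slow cell with this label, the coefficients used differ from their frozen values by at most $C\eta$ on $4D$. Hence
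\begin{equation}\label{frozen}
|\tilde G_e-G_e|\le e^{-L}e^{h_{e'}}\quad\text{on $4D$, for $e\subset N$ and every edge $e'$ of $N$.}
\end{equation}
Apply Lemma \ref{const} to the frozen functions of the representatives, to get $\Psi_N$. Put $\Psi=\sum_N\Psi_N$.

\textit{Step 2: the first estimate.} Rescale so that $D=D_1$. For a node $N$, take a holomorphic function $U_N$ without zeros such that $\log|U_N|=h_e$ for one edge $e$ of $N$. For $z\in D_3$ consider the norm on $V$ given by
$$\nu^0(v)=|U_N(z)|\sup_{|\zeta-z|<1/L}|v/U_N|(\zeta).$$
By \eqref{gap} and \eqref{frozen}, $\nu^0(\tilde G_e)\le C_Kd^0_e$ for the edges of $N$. By Cauchy's estimates, $W_l(z,\nu^0)\le CL^C$. Lemmas \ref{const} and \ref{rules} give $\Psi\le\hat w+C_K\log L$ on $D_3$.

At a point of $D_1$ whose distance from all zeros is at least $1/C_K$, the same lemmas give $\Psi\ge\hat w-C_K$. With $\Lambda=\max_{10D}\lambda$, the function
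$$v=\Psi-\hat w+C\log(\lambda/\Lambda)+C\Lambda^2|z|^2$$
is subharmonic by \eqref{psi}. So its $L^1$ norm and its Riesz mass on $D_2$ are at most $C_K\log L$. This proves the first estimate.

\textit{Step 3: an upper bound near zeros.} Let $r=\rk I$ and $x=(k+1-r)/2$. Let $e^{-\sqrt L}\le\delta\le1/L$, and let $z\in D_2$ be a generic point at distance at least $\delta$ from all zeros of the $G_e$. We claim that
\begin{equation}\label{key}
v(z)\le w_I(z)-\hat w_I(z)+r\Bigl(x+\frac k2\Bigr)\log\frac1\delta+C_K\log L.
\end{equation}

For each node, consider the norm on $V'$ given by
$$\nu^1(v')=\delta^{-x}|U_N(z)|\sup_{|\zeta-z|<\delta/2}|v'/U_N|(\zeta).$$
Let $\nu$ be the norm on $V$ whose unit ball is the convex hull of the unit balls of $\nu^0$ and $\nu^1$. To bound $W_l(z,\nu)$, we may take each function from one of these two balls, and at most $r$ of them from the second. The $i$-th derivative of $|U_N(z)|\,v/U_N$ at $z$ is at most $CL^i$ on the first ball, and at most $C\delta^{x-i}$ on the second. Lemma \ref{num} therefore gives
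$$\log W_l(z,\nu)\le\frac r{k+1}\binom{l+1}2\log\frac1\delta+C\log L.$$

For an edge $e$ of $N$ put $d_e=\nu(\tilde G_{\bar e})$. Since $\sum H_N=k+1$, Lemma \ref{const} yields
$$\Psi(z)\le\sum_Nw_N(d)+\frac{rk}2\log\frac1\delta+C\log L.$$
We have $\delta^Kd^0_e/C_K\le|\tilde G_{\bar e}(z)|\le d_e\le C_Kd^0_e$, and $\delta^K$ is much larger than $e^{-cL}$. By \eqref{gap}, $d$ is a metric to which Lemma \ref{rules}(ii) applies. For $e\prec\cC_I$, \eqref{gap} and \eqref{frozen} also give
$$d_e\le\nu^0(\tilde G_{\bar e}-\tilde G_e)+\nu^1(\tilde G_e)\le C_K\delta^{-x}|G_e(z)|.$$
Both parts of Lemma \ref{rules}(i) now apply, and
$$\sum_Nw_N(d)\le\hat w(z)-\hat w_I(z)+w_I(z)+x\,\kappa(\cC_I)\log\frac1\delta+C_K.$$
This proves \eqref{key}.

\textit{Step 4: the second estimate.} Keep only the marks in $D_1$. They occupy at most $K$ points. Put $B_j=(\log L)^{2j+2}$ and $\delta_j=e^{-B_j}$. There is $j\le K^2/c_0+1$ such that, for every marked point $a$, the annulus $\delta_{j+1}<|z-a|<\delta_j$ has mass at most $c_0$. The marked points then form clusters of diameter at most $\delta_{j+1}$, at mutual distances at least $\delta_j$.

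Choose a point $a$ in a cluster, and let $s$, $I$, $r$ be the data of that cluster. Lemma \ref{cluster} applies, since $L$ is large. As $r\le s$, it gives
\begin{align*}
\slope(w_I)-r\Bigl(x+\frac k2\Bigr)&\ge(1-\vartheta)\sum m_{z,i}-(r-1)s-r(k+1-r)\\
&\ge(1-\vartheta)\sum m_{z,i}-ks=\sigma(\text{cluster}).
\end{align*}

On the part $\mathcal A'$ of the annulus, $\log|G_e|=h_e+n_e\log|z-a|+O_K(B_j)$. Evaluating near its outer circle and using \eqref{harnack} and Harnack's inequality, we see that $h_F-h_{e(F)}=O_K(B_j)$. Thus
$$w_I-\hat w_I=-\slope(w_I)B_{j+1}+O_K(B_j)\quad\text{on }|z-a|=10\delta_{j+1}.$$
By \eqref{key}, the mean of $v$ on this circle is at most $-\sigma(\text{cluster})B_{j+1}+C_KB_j$. Its mean on $|z-a|=1$ is at least $-C_K\log L$. By Jensen's formula, the difference of the two means is at most
$$\Delta v\bigl(|z-a|<\delta_j/3\bigr)\,B_{j+1}+C_KB_j\log L.$$
Hence $\Delta v(|z-a|<\delta_j/3)\ge\sigma(\text{cluster})-C_K/\log L$. These discs are disjoint, and their number is at most $\mu(D)$. Since $\chi$ varies by at most $C\delta_j$ on each of them and $\Delta v\ge0$, the second estimate follows.
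\end{proof}

\noindent{\bf 3.4. Proof of Proposition \ref{local}.}
We may assume that $M=\mu(D_2)$ and $\tau(D_2)$ are finite. We choose $K$ large, then $B$ large in terms of $K$, and put $L=B^4$.

\textit{Step 1: cells.} Let $Z\subset D_{3/2}$ consist of the atoms of mass at least $K/4$, the centres of the minimal dyadic squares in $D_{3/2}$ of mass at least $K/4$, and a fixed $1/100$-net. Then $\sharp Z\le8M/K+C$. Every dyadic square in $D_{3/2}$ of mass at least $K/4$ contains a point of $Z$.

Put $d(z)=\operatorname{dist}(z,Z)$. Cover $\overline D_1\setminus Z$ by Whitney discs $D$ of radius $\rho_D=d(z_D)/1000$, such that the discs $10D$ have bounded overlap. Each $D$ is a cell, because $10D$ is covered by four dyadic squares which miss $Z$. Let $\chi_D$ be a subordinate partition of unity with $|\nabla^j\chi_D|\le C\rho_D^{-j}$ for $j\le2$.

\textit{Step 2: annuli.} Consider the nonempty sets $Y\subsetneq Z$ with $\operatorname{dist}(Y,Z\setminus Y)>100\operatorname{diam}Y$. They are nested or disjoint, so there are at most $2\sharp Z$ of them. Choose $a_Y\in Y$. The annuli
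$$4\operatorname{diam}Y<|z-a_Y|<\tfrac14\operatorname{dist}(Y,Z\setminus Y)$$
are pairwise disjoint, and $d(z)$ is comparable to $|z-a_Y|$ on them.

At most $C\sharp Z$ cells are not contained in one of these annuli. Indeed, let $D$ be such a cell, let $d=d(z_D)$, and let $a\in Z$ be nearest to $z_D$. Then some $a'\in Z$ satisfies $d/100\le|a-a'|\le100d$. Choose nested maximal $2^j$-separated subsets $Z_j\supset Z_{j+1}$ of $Z$. For $d/1000<2^j\le d/500$, some point of $Z_j\setminus Z_{j+17}$ lies within $Cd$ of $z_D$. Each point of $Z$ arises in this way from boundedly many cells.

Cut these annuli along concentric circles into open annuli $\mathcal A$ of mass at most $c_0$. There are at most $C(M+1)$ of them. If the logarithmic length of $\mathcal A$ exceeds $4B$, take a radial function $0\le\varphi_{\mathcal A}\le1$ supported in $\mathcal A$. Let it vanish within logarithmic distance $B$ of the boundary circles and equal $1$ beyond distance $2B$, with $|\nabla^j\varphi_{\mathcal A}|\le C(B\,d(z))^{-j}$. Each point of $Z$ is the centre of an $\mathcal A$ which is a punctured disc, and there we extend $\varphi_{\mathcal A}$ by $1$.

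By Lemma \ref{thin}, $w=\sum_Ac_A\log|G_{e(E(A))}|+O(1)$ on the support of $\varphi_{\mathcal A}$. Also $\sum\int|\Delta(\chi\varphi_{\mathcal A})|\le C+C(M+1)/B$. With \eqref{leaf}, we obtain
\begin{equation}\label{necks}
\sum_{\mathcal A}\int w\,\Delta(\chi\varphi_{\mathcal A})\ge\int_Z\chi\,d\sigma-C-\frac{C(M+1)}B.
\end{equation}
Put $\theta=1-\sum\varphi_{\mathcal A}$. It equals $1$ at the marked points outside $Z$. From now on we consider only the cells meeting the support of $\theta$. Their number is $n_0\le CB(M+1)$.

\textit{Step 3: choice of labels.} At most $C\eta^{-4}\tau(D_2)$ cells are not slow. We claim that the threshold and the grid can be chosen so that at most
\begin{equation}\label{cuts}
C_K(n_0+M+L)/B^2
\end{equation}
pairs of intersecting slow cells $D,D'$ have different labels.

Choose $s_0$ uniformly in $[L,2L]$ and translate the grid at random. The grid distinguishes a given pair with probability at most $C\eta$.

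Fix two edges $e,e'$, and let $g$ be the oscillation of $h_e-h_{e'}$ on $3D$. The harmonic majorants for $D$ and $D'$ differ by at most $C_K$ at $z_{D'}$, since both are close to $\log|G_e|$ in the mean. So the two central values of $h_e-h_{e'}$ differ by at most $g+C_K$. If $g\le\sqrt L$, the threshold separates them with probability at most $C_K/\sqrt L$.

Suppose that $g>\sqrt L$ and that $s_0$ separates them. Then $|h_e-h_{e'}-s_0|\le C_K$ somewhere in $3D$. Apply \eqref{harnack} to the two functions $G_e$ and $e^{s_0}G_{e'}$, and use Harnack's inequality. We find that
$$\tfrac12\log\bigl(|G_e|^2+e^{2s_0}|G_{e'}|^2\bigr)$$
has Riesz mass at least $c\sqrt L$ in $10D$. This function differs from $u_{\{e,e'\}}$ by at most $2L$, so its mass in $D_{3/2}$ is at most $M+CL$. Hence there are at most $C(M+L)/\sqrt L$ such cells. This proves the claim.

\textit{Step 4: summation.} On $U=D_2\setminus Z$ put
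$$\lambda=\frac1B\Bigl(\sum_{a\in Z}|z-a|^{-t}\Bigr)^{1/t},$$
with $t$ so large that $(\sharp Z)^{1/t}\le2$. Then $\log\lambda$ is subharmonic on $U$, with total mass at most $\sharp Z$. On each cell, $\rho_D\lambda$ is comparable to $1/B$, and the hypotheses of Lemma \ref{cell} hold.

For a cell which is not slow, we use only
$$\int w\,\Delta(\chi\theta\chi_D)\ge-CK,\qquad\sigma(D)\le CK.$$
For a label $\ell$, let $\Psi_\ell$ be given by Lemma \ref{cell}, and let $\chi_\ell$ be the sum of the $\chi\theta\chi_D$ over the slow cells with that label. Then
$$\int w\,\Delta\chi_\ell\ge\int\Psi_\ell\,\Delta\chi_\ell-\int|w-\Psi_\ell|\,|\Delta\chi_\ell|.$$
We apply the second estimate of Lemma \ref{cell} to each $\chi\theta\chi_D$. The errors add up to at most $C(n_0/B^2+\sharp Z)+C_KM/\log L$.

If all neighbours of $D$ are slow and have its label $\ell$, then $\chi_\ell=\chi\theta$ on $D$. In that case $\rho_D^2|\Delta\chi_\ell|\le C(\rho_D^2+B^{-2})$ there. On the other cells, $\rho_D^2|\Delta\chi_\ell|\le C$. By the first estimate of Lemma \ref{cell} and \eqref{cuts},
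$$\sum_\ell\int|w-\Psi_\ell|\,|\Delta\chi_\ell|\le C_K\log L\Bigl(1+\frac{n_0+M+L}{B^2}+\eta^{-4}\tau(D_2)\Bigr).$$
Adding these estimates to \eqref{necks}, we get
$$\int w\,\Delta\chi\ge\int\chi\,d\sigma-\Bigl(\frac CK+\frac{C_K}{\log B}\Bigr)M-C_{K,B}\bigl(\tau(D_2)+1\bigr).$$
The proposition is proved.\hfill$\square$

\section{Proof of Theorem \ref{main}}

Put $T_a=\max_iT_{a_i}$. If $k=0$, then $T_f=O(T_a)$ and there is nothing to prove. If all $a_i$ are constant, the theorem is that of Cartan and Nochka. So we assume that $k\ge1$ and that some $a_i$ is nonconstant. Then $\log r=O(T_a(r))$.

\textit{Step 1: the weighted set.} Suppose that $f_0,\dots,f_k$ is a basis of the $\cR$-span of the coordinates of $f$, and identify this span with $\cR^{k+1}$. Put $g_i=(f,a_i)$. Dividing $g_i$ by a nonzero coordinate of $a_i$, we get a nonzero vector of $\cR^{k+1}$, and any $n+1$ of these vectors span. They define our matroid. Evaluating them at a generic point, we obtain weights $\omega_i$ from Lemma \ref{nochka}.

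Fix $0<\vartheta<1$ and put $\vartheta'=\vartheta/(2k+2)$. Let $\mathcal L_I$ be the span of the vectors with indices in $I$, and choose $k+1-\rk I$ linear forms defining it. Let $\Lambda_s\subset\cR$ be the additive group generated by the monomials of degree at most $s$ in the coefficients of all these forms. It is free, and its rank $u_s$ grows at most polynomially. Choose $s$ with $u_{s+1}\le(1+\vartheta')u_s$.

Let $\Gamma$ be a cube of large side $t$ with respect to a basis of $\Lambda_s$. Each of our forms maps $\Omega=\Gamma^{k+1}$ into a cube of side $O(t)$ in $\Lambda_{s+1}$. So it takes at most $(\sharp\Gamma)^{1+2\vartheta'}$ values on $\Omega$.

Give each point of $\Omega$ the weight $1/(\sharp\Omega\log\sharp\Gamma)$, and let $\cC_I$ be the partition by cosets of $\mathcal L_I$. It has at most $(\sharp\Gamma)^{(1+2\vartheta')(k+1-\rk I)}$ blocks, and each block has at most $(\sharp\Gamma)^{\rk I}$ points. Hence \eqref{data} holds.

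\textit{Step 2: the system.} Put $G_\alpha=P\sum_j\alpha_jf_j$ for $\alpha\in\Omega$. Here $P\not\equiv0$ is a polynomial in the $a_{ij}$, homogeneous of some degree $d$ in each $a_i$, which clears denominators. More precisely, we require that the $P\alpha_j$ be such polynomials. We also require that, whenever some $G_e$ is expressed through $g_i$ with independent indices, the coefficients be multihomogeneous polynomials in the $a_{ij}$.

The $G_\alpha$ are entire and pairwise distinct. Put $A=\prod_i\|a_i\|^d$ and $y_i=\log(\|f\|\|a_i\|/|g_i|)\ge0$. For independent $J$ and $e\prec\cC_J$ we have
$$|G_e|\le CA\|f\|\max_{i\in J}e^{-y_i}.$$
By \eqref{int} and \eqref{data}, for every basis $I$,
$$w\le(k+1)\log(A\|f\|)-(1-\vartheta)\sum_{i\in I}y_i+C.$$
By Cramer's rule, the $(n+1)$-th largest $y_i$ is at most
$$\sum_{\sharp J=n+1}\log\frac{\prod_{i\in J}\|a_i\|}{|\det a_J|}+C,$$
whose spherical mean is $O(T_a)$. Let $\bar w(t)$ be the mean of $w$ on the sphere of radius $t$. Then \eqref{greedy} and Jensen's formula give
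\begin{equation}\label{upper}
\bar w(t)\le(k+1)T_f(t)-(1-\vartheta)\sum_i\omega_i\bigl(T_f(t)-N_{g_i}(t)\bigr)+O(T_a(t)).
\end{equation}

On almost every complex line through the origin, $v_\alpha=\alpha$ and $\mathbf f=P(f_0,\dots,f_k)$ form a system with the same data. At each point $z\ne0$ of the line, apply \eqref{greedy} to the numbers $((1-\vartheta)\ord_zg_i-k)^+$. Mark those indices of the basis for which this number is positive, with $m_{z,i}=\ord_zg_i$. By the choice of $P$, this is a marking on every bounded disc. Almost every line misses the indeterminacy set of $f$ outside the origin, so Cramer's rule gives
\begin{equation}\label{sigma}
\sigma(\{z\})\ge\sum_i\omega_i\bigl((1-\vartheta)\ord_zg_i-\min(\ord_zg_i,k)\bigr)-q\sum_J\ord_z\det a_J.
\end{equation}

\textit{Step 3: integration.} Let $r$ be large, let $0<\delta<1$, and put $R=r+2\delta$. Let $\phi_0$ be a fixed smooth probability density on $[1,2]$, and let $\phi_1\le2/\delta$ be one on $[r,r+\delta]$. On a line, put
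$$\psi(z)=\int\log^+\frac t{|z|}\,\bigl(\phi_1(t)-\phi_0(t)\bigr)\,dt.$$
Then $\psi(z)=\int_{|z|}^\infty h(t)\,dt/t$, where $0\le h\le1$ and $h=1$ on $[2,r]$.

Split $h$ smoothly into dyadic pieces for $t\le R/16$. Split the remaining part of $\psi$ by a Whitney partition of unity for $D_R$. We obtain $\psi=\sum t_j\chi_j$, where each $\chi_j$ is a test function of Proposition \ref{local} transplanted to a disc $D^j$ with $2D^j\subset D_R$. A dyadic piece has weight $t_j\le C$. A Whitney piece at distance $\rho\ge\delta$ from the boundary has weight $t_j\le C\rho/R$. Therefore
$$\sum t_j\le C\log\frac R\delta,\qquad\sum t_j1_{2D^j}(z)\le C\log\frac R{\max(|z|,1)}.$$
For every $\epsilon'>0$, Proposition \ref{local} gives
$$\int w\,\Delta\psi\ge\int_2^r\sigma(D_t)\frac{dt}t-\epsilon'\int_1^R\mu(D_t)\frac{dt}t-C_{\epsilon'}\Bigl(\int_1^R\tau(D_t)\frac{dt}t+\log\frac R\delta\Bigr).$$
The constants do not depend on the line.

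We average over all lines. The left side becomes $\int\bar w\,\phi_1\,dt+O(1)$. Since $u_F\le\log(A\|f\|)+C$, the integral of $\mu$ becomes at most $CT_f(R)+O(T_a(R))$, with $C$ independent of $\epsilon'$. The coefficients of the system lie in $\cR$, so the integral of $\tau$ becomes $O(T_a(R))$. Almost every line meets the divisors of the $g_i$ transversally at smooth points, except possibly at the origin, which contributes $O(\log r)$. Hence \eqref{sigma} yields
\begin{equation}\label{lower}
\begin{split}
\int\bar w\,\phi_1\,dt\ge{}&\sum_i\omega_i\bigl((1-\vartheta)N_{g_i}(r)-N^{[k]}_{g_i}(r)\bigr)\\
&-C\epsilon'T_f(R)-O\Bigl(T_a(R)+\log\frac R\delta\Bigr).
\end{split}
\end{equation}

Put $T^*=2+T_f+\sum T_{a_i}+\sum N_{g_i}$ and $\delta=T^*(r)^{-2}$. By Borel's growth lemma, $T^*(R)\le T^*(r)+1$ outside a set of finite measure. For such $r$, each summand of $T^*$ varies by at most $1$ on $[r,R]$, and $\log(R/\delta)=o(T_f(r))+O(T_a(r))$. Comparing \eqref{upper} and \eqref{lower}, we obtain
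$$\|\quad\Bigl((1-\vartheta)\sum_i\omega_i-k-1-C\epsilon'\Bigr)T_f(r)\le\tilde\omega\sum_iN^{[k]}_{g_i}(r)+O(T_a(r)).$$
Now $\sum\omega_i-k-1=\tilde\omega(q-2n+k-1)$. We divide by $\tilde\omega$, and choose first $\vartheta$ and then $\epsilon'$ small enough. The theorem is proved.\hfill$\square$

\section{Proof of Theorem \ref{uni}}

We use the auxiliary functions of \cite{CY} and \cite[\S4]{Q1}. In both cases $q\ge2n+3$.

Suppose that $f\ne g$. By general position, at most $n$ of the quotients $(f,a_i)/(g,a_i)$ can coincide. Number the hyperplanes modulo $q$ so that equal quotients are consecutive. Then
$$P_i=(f,a_i)(g,a_{i+n})-(g,a_i)(f,a_{i+n})\not\equiv0.$$
The function $P_i$ vanishes on every $Z_j$. For $j=i$ and $j=i+n$, its order there is at least the smaller of the orders $\nu,\nu'$ of $(f,a_j)$ and $(g,a_j)$. This is at least $\min(\nu,n)+\min(\nu',n)-n$.

Put
$$T=T_f+T_g,\qquad N=\sum_i\bigl(N^{[n]}_{(f,a_i)}+N^{[n]}_{(g,a_i)}\bigr),\qquad\overline N=\sum_iN^{[1]}_{(f,a_i)}\ge\frac N{2n}.$$
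Jensen's formula gives $N_{P_i}\le T+o(T)$. Summing over $i$, we get
$$qT+o(T)\ge2N+(q-2n-2)\overline N\ge\frac{q+2n-2}{2n}N.$$

By Theorem \ref{main}, $\|\ N\ge(q-c-\epsilon)T-o(T)$, where $c=2n$ in case (a) and $c=n+1$ in case (b). (A mapping of rank one over $\cR$ has characteristic $o(T)$, so it causes no exception.) Hence
$$2nq\ge(q+2n-2)(q-c).$$
For $c=2n$ this says $(q-n-1)^2\le5n^2-2n+1$. For $c=n+1$ it says $(q-2n-2)(q+n-1)\le0$. Each contradicts the corresponding hypothesis, so $f=g$.\hfill$\square$

\end{document}
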